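\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\def\re{\mathbb R}
\def\h{\mathbb H}
\def\hr{\mathbb H^2\times\mathbb R}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\qed{\hfill $\square$\medskip}
\DeclareMathOperator{\Hess}{Hess}

\title{A Classification Theorem for Properly Embedded\\
$H=\frac12$ Planes in $\hr$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\em We prove that every properly embedded, simply connected surface with
constant mean curvature $H=\frac12$ in $\hr$ is an entire vertical graph or a
horocylinder. The main step is a halfspace type theorem that holds for any
topology: the non mean convex side of a properly embedded $H=\frac12$ surface
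meets every horoball in a connected set. It is obtained from a maximum principle
for functions of two points.}
\end{abstract}

\section{Introduction}

W. Meeks proved that no properly embedded plane in $\re^3$ has nonzero constant
mean curvature \cite{Me}. In $\h^3$, at the critical value $H=1$, P. Collin,
L. Hauswirth and H. Rosenberg proved that the horosphere is the only properly
embedded plane \cite{CHR}. This paper solves the corresponding problem in $\hr$,
where the critical value is $H=\frac12$.

For $H>\frac12$ there are no properly embedded planes in $\hr$ \cite{NR,EGR}. For
$H=\frac12$ two kinds are known. The first are the {\em horocylinders}, products
of a horocycle with $\re$. The second are the entire vertical graphs, an infinite
dimensional family that I. Fern\'andez and P. Mira described in terms of
holomorphic quadratic differentials \cite{FM}. The vertical halfspace theorem of
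B. Nelli and R. Sa Earp \cite{NS} singles out the rotational graph among the
surfaces that lie on its mean convex side, and L. Mazet extended it to all entire
graphs \cite{Ma2}. We show that there is no third kind. All surfaces are assumed
connected and without boundary.

\begin{theo}\label{main}
Let $\Sigma$ be a simply connected surface, properly embedded in $\hr$, with
constant mean curvature $H=\frac12$. Then $\Sigma$ is an entire vertical graph or
a horocylinder.
\end{theo}

The closest earlier result is due to L. Hauswirth, A. Menezes and M. Rodr\'\i guez
\cite{HMR}: a properly embedded $H=\frac12$ surface of finite topology
{\em contained in $\h^2\times[0,\infty)$} is an entire graph. In Theorem
\ref{main} nothing is assumed about the position of $\Sigma$, its curvature, its
stability or its behavior at infinity. The statement fails for the embedded
rotational annuli, and for the properly immersed planes invariant under parabolic
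translations \cite{Sa}.

A properly embedded $H=\frac12$ surface divides $\hr$ into two components. Its
mean curvature vector points into one of them, the {\em mean convex side}. By a
{\em horoball} we mean the open mean convex side of a horocylinder. Theorem
\ref{main} is a consequence of the following result, in which the topology is
arbitrary.

\begin{theo}\label{horo}
Let $\Sigma$ be a properly embedded surface in $\hr$ with $H=\frac12$, and let $U$
be the complement of its open mean convex side. Then, for every horoball $B$, the
set $U\cap B$ is connected or empty.
\end{theo}

In \cite{NS} it is conjectured that a properly embedded $H=\frac12$ surface cannot
lie in the mean convex side of another one. Parallel copies of entire graphs and
of horocylinders have to be excepted. When the outer surface is simply connected,
there is no other exception.

\begin{coro}\label{strong}
Let $\Sigma,\Sigma'$ be properly embedded surfaces with $H=\frac12$. Assume that
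$\Sigma$ is simply connected and that $\Sigma'$ lies in its mean convex side. Then
either $\Sigma$ is an entire graph and $\Sigma'$ is a vertical translate of it, or
both are horocylinders.
\end{coro}

We use the maximum principle in the following classical form.

\medskip
{\bf Maximum Principle.} {\em Suppose that two $H=\frac12$ surfaces are tangent at
$q$, with the same mean curvature vector, and do not coincide near $q$. Then, in a
small disk around $q$, the difference of their graphing functions vanishes exactly
on $2k\geq4$ arcs issuing from $q$, and has alternating signs on the $2k$ sectors
between them.}
\medskip

The idea of studying $\Sigma$ through its tangent horospheres comes from
\cite{CHR}, and tangent rotational graphs are used similarly in \cite{HMR}. The
new ingredient is Theorem \ref{horo}. To prove it, we take one point in each of
two components of $U\cap B$, and maximize a function that rewards their depth in
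$B$ and penalizes their distance. Two-point arguments go back to T. Frankel
\cite{F}; the reflection in the chord joining the two points is borrowed from
B. Andrews \cite{A} and S. Brendle \cite{B}. The difficulty here is that
horocylinders have exactly the critical mean curvature and are not umbilic, so
that the reward must be chosen with care. We start with a large reward, and show
that it can be lowered step by step until it is bounded, which is contradictory.

We do not treat positive genus, where we expect the following.

\medskip
{\bf Conjecture.} {\em Theorem \ref{main} holds for surfaces of finite genus with
one end.}

\section{Two-Point Maximum Principle}

We use the halfplane coordinates $(x,y)$ on $\h^2$, the height $t$, and the
{\em depth} $b=\log y$. Every horoball is congruent to $B=\{b>0\}$. Set
$\beta=\nabla b$ and let $e^h$ be the horizontal part of a vector $e$. Then
\begin{equation}\label{hessb}
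\Hess b\,(e,e)=\la e,\beta\ra^2-|e^h|^2 .
\end{equation}
We also view $\h^2$ as the hyperboloid $\la P,P\ra=-1$ in Minkowski space
$\mathbb L^3$, so that the points $X=(P,t)$ of $\hr$ lie in
$\mathbb L^4=\mathbb L^3\times\re$. There is a constant null vector $n_0$ with
$\la P,n_0\ra=-1/y$, and $P+\beta=y\,n_0$.

For two distinct points $X_i=(P_i,t_i)$ of depths $b_i=\log y_i$, put
$$w=X_1-X_2,\qquad T=t_1-t_2,\qquad c=2\cosh {\rm dist}(P_1,P_2)-2,$$
$$D=\la w,w\ra=c+T^2,\qquad \rho_1=y_1/y_2,\qquad \rho_2=y_2/y_1 .$$
Since $c=\big((x_1-x_2)^2+(y_1-y_2)^2\big)/(y_1y_2)$, we have
$(\rho_i-1)^2\leq\rho_i c$.

We say that a $C^2$ function $F$ of two points is {\em extremal} at $(X_1,X_2)$ if
there are unit vectors $N_i$ at $X_i$, with $\nabla_iF=|\nabla_iF|\,N_i$, such that
\begin{equation}\label{test}
\sum_{k=1}^2\Hess F(V_k,V_k)+s_1^2|\nabla_1F|+s_2^2|\nabla_2F|\leq0,
\qquad V_k=(s_1e_k,s_2f_k),
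\end{equation}
for all $s_1,s_2\in\re$ and all orthonormal bases $(e_k)$ of $N_1^\perp$ and
$(f_k)$ of $N_2^\perp$. This is a closed condition on the $2$-jet of $F$. It is
preserved if $F$ is composed with a function of positive derivative, or is
replaced by a function with the same gradient and a smaller Hessian.

\begin{lemma}\label{max}
Let $U$ be as in Theorem \ref{horo}. If $F$ has a local maximum on $U\times U$ at
$(X_1,X_2)$, then $F$ is extremal there.
\end{lemma}

{\bf Proof.} If $X_i\in\Sigma$, let $N_i$ be the unit normal pointing out of $U$.
Then $\nabla_iF=|\nabla_iF|N_i$, and the second fundamental form with respect to
$N_i$ has trace $1$. If $X_i$ is interior to $U$, then $\nabla_iF=0$, and we use a
small piece of a horocylinder through $X_i$ in place of $\Sigma$. The left side of
(\ref{test}) is the sum of the second derivatives of $F$ along the two pairs of
geodesics of these surfaces with initial velocities $V_1$ and $V_2$. \qed

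We now compute (\ref{test}) for the functions
$$G=u_1(b_1)+u_2(b_2)-\log D .$$
At the given pair let $r_i=u_i'\geq0$ and $v_i=-u_i''$, and define
\begin{align*}
g_i&=r_i+r_i^2-v_i, & E_i&=2v_i-r_i-r_i^2,\\
K_i&=c+Dr_i, & j_i&=1-r_i(\rho_i-1),\\
h_i&=(1+r_i)c+\rho_ir_iT^2, & A_i&=(1+r_i)^2c+\rho_ir_i^2T^2,\\
\mu_i&=D\,|\nabla_iG|, & \delta_i&=\mu_i-K_i,\qquad \sigma_i=\mu_i+K_i .
\end{align*}
Expanding, one finds
\begin{equation}\label{ident}
h_iK_i+j_i\,cT^2=DA_i .
\end{equation}

\begin{lemma}\label{formula}
One has $\mu_i^2=K_i^2+4Dj_i\geq4T^2$; in particular $\delta_i\sigma_i=4Dj_i$. If
$\mu_1,\mu_2>0$ and $G$ is extremal, then
\begin{equation}\label{key}
Q_1\geq0,\qquad Q_2\geq0,\qquad Q_1Q_2\geq4L_1L_2,
\end{equation}
where, for $\{i,k\}=\{1,2\}$,
\begin{align}
Q_i&=2D\big[A_i+E_i(T^2+\rho_ic)+2g_i(\rho_i-1)^2+8j_i\big]
-\delta_i^2\Big(\mu_i+\frac{K_i}2\Big),\label{Q}\\
L_i&=\sigma_k\Big(h_i+\frac{\delta_i\,cT^2}{2D}\Big)+\delta_i(\sigma_k-h_k)
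+2D(1+j_1j_2).\label{L}
\end{align}
\end{lemma}

{\bf Proof.} Let $n_i=P_i+\beta_i=y_in_0$. Then $\la n_i,P_i\ra=-1$,
$\la n_i,P_k\ra=-\rho_i$ and $\la w,P_1\ra=-\la w,P_2\ra=c/2$. The gradients of $D$
are $\nabla_1D=2w+cP_1$ and $\nabla_2D=-2w+cP_2$. Hence
$$D\,\nabla_iG=z_i-K_iP_i,\qquad z_1=Dr_1n_1-2w,\qquad z_2=Dr_2n_2+2w .$$
We have $\la z_i,P_i\ra=-K_i$ and $\la z_i,z_i\ra=4Dj_i$, which gives the formula
for $\mu_i^2$. The vertical component of $D\nabla_iG=\mu_iN_i$ is $\mp2T$, and its
component along $\beta_i$ is $K_i-2(\rho_i-1)$. So, with
$\nu_i=\la N_i,\partial_t\ra$,
\begin{equation}\label{normal}
\mu_i^2\nu_i^2=4T^2,\qquad
\mu_i^2\big(1-\la N_i,\beta_i\ra^2\big)=4\big(T^2+\rho_ic-(\rho_i-1)^2\big).
\end{equation}

Let $e\perp N_1$ and $f\perp N_2$ be tangent to $\hr$, and let $V=(e,f)$. Then
$$2\la w,e\ra=Dr_1\la e,\beta_1\ra,\qquad -2\la w,f\ra=Dr_2\la f,\beta_2\ra,$$
$$\Hess D(V,V)=2\la e-f,e-f\ra+c\,(|e^h|^2+|f^h|^2).$$
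Let $R$ be the reflection $Rz=z-2\la z,w\ra w/D$ of $\mathbb L^4$. Using
(\ref{hessb}) we get
\begin{align*}
D\Hess G(V,V)=4\la e,Rf\ra&-2|e|^2-K_1|e^h|^2+Dg_1\la e,\beta_1\ra^2\\
&-2|f|^2-K_2|f^h|^2+Dg_2\la f,\beta_2\ra^2 .
\end{align*}
Therefore (\ref{test}) reads
$4s_1s_2\sum_k\la e_k,Rf_k\ra\leq s_1^2q_1+s_2^2q_2$, where
$$q_i=4+K_i(1+\nu_i^2)-Dg_i\big(1-\la N_i,\beta_i\ra^2\big)-\mu_i .$$
Thus $q_i\geq0$ and $q_1q_2\geq4\Lambda^2$, where $\Lambda$ is the sum of the
singular values of the matrix $S=(\la e_k,Rf_l\ra)$. By (\ref{normal}),
\begin{equation}\label{Q2}
\mu_i^2q_i=(4-\delta_i)\mu_i^2+4K_iT^2-4Dg_i\big(T^2+\rho_ic-(\rho_i-1)^2\big).
\end{equation}
This equals $Q_i$, in view of the identities (we drop the index)
$$\delta\mu^2=2DjK+\delta^2(\mu+K/2),$$
$$4K^2+4KT^2-2DjK=2DK(1+r+r\rho)=2D\big[A+r(1+r)(T^2+\rho c)\big].$$

It remains to estimate $\Lambda^2=|S|^2+2|\det S|$. The families
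$(e_1,e_2,P_1,N_1)$ and $(Rf_1,Rf_2,RP_2,RN_2)$ are orthonormal bases of
$\mathbb L^4$. Put
$$a_{00}=\la P_1,RP_2\ra,\ \ a_{01}=\la P_1,RN_2\ra,\ \
a_{10}=\la N_1,RP_2\ra,\ \ a_{11}=\la N_1,RN_2\ra .$$
If $\Pi,\Pi'$ are the orthogonal projections onto the two planes spanned by the
$e_k$ and by the $Rf_k$, then
$$|S|^2={\rm tr}\,\Pi\Pi'={\rm tr}\,(I-\Pi)(I-\Pi')
=a_{00}^2-a_{01}^2-a_{10}^2+a_{11}^2 .$$
Complementary minors of a Lorentz matrix agree up to sign, so
$|\det S|=|a_{00}a_{11}-a_{01}a_{10}|$. It follows that
\begin{align*}
\Lambda^2&\geq(a_{00}-a_{11})^2-(a_{01}-a_{10})^2\\
&=\la P_1+N_1,R(P_2-N_2)\ra\,\la P_2+N_2,R(P_1-N_1)\ra .
\end{align*}
Now $\mu_i(P_i+N_i)=\delta_iP_i+z_i$ and $\mu_i(P_i-N_i)=\sigma_iP_i-z_i$. From
$Rz_1=Dr_1n_1+2j_1w$ and $Rz_2=Dr_2n_2-2j_2w$ we obtain
$$\la P_1,RP_2\ra=-1-\frac{cT^2}{2D},\qquad \la P_i,Rz_k\ra=-h_k,\qquad
\la z_1,Rz_2\ra=2D(1+j_1j_2).$$
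Hence $\mu_1\mu_2\la P_i+N_i,R(P_k-N_k)\ra=-L_i$, and (\ref{key}) follows. \qed

The reward that we use is a smoothed minimum of the two depths. For $a>0$ set
$$m_a=\min(b_1,b_2)+\int_0^{|b_1-b_2|}\frac{d\ell}{2+(e^\ell-1)/a},\qquad
C_a=\int_0^\infty\frac{d\ell}{2+(e^\ell-1)/a}.$$
The function $m_a$ is $C^2$, because the integrand equals $\frac12$ at $\ell=0$.
Moreover $0\leq m_a-\min(b_1,b_2)\leq C_a$, and $C_a\to0$ as $a\to0$. From now on
$\eps_0=10^{-3}$.

\begin{prop}\label{noext}
There are $\eta_0>0$ and $D_0>8$ with the following property. Let
$F=\Phi(m_a)-\log D$, and consider a pair at which $D\geq D_0$. Put $\eta=\Phi'$ at
this pair, and assume one of the following.
\begin{itemize}
\item[(i)] $a=10$, \ $0\leq\eta\leq\eta_0$ \ and \ $|\Phi''|\leq\eps_0\eta$.
\item[(ii)] $\eta\geq\eta_0/2$, \ $2.6\leq a\eta\leq2.8$ \ and \
$|\Phi''|\leq\eps_0\eta^2$.
\end{itemize}
Then $F$ is not extremal at this pair.
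\end{prop}

{\bf Proof.} Label the points so that $\rho:=\rho_1\geq1$, and put
$$p=\frac1{2+(\rho-1)/a},\qquad r_1=\eta p,\qquad r_2=\eta(1-p),\qquad
\omega=\frac{\eta p^2\rho}{a}.$$
As a function of $(b_1,b_2)$, the reward $\Phi(m_a)$ has gradient $(r_1,r_2)$ and
Hessian
$$\mathcal H=-\omega\,(db_1-db_2)^2+\Phi''\,\big(p\,db_1+(1-p)\,db_2\big)^2 .$$
Suppose that $F$ is extremal and that $v_1,v_2$ satisfy
\begin{equation}\label{below}
\mathcal H\geq-v_1\,db_1^2-v_2\,db_2^2 .
\end{equation}
Then the function $G$ with data $r_i,v_i$ is extremal too. In both cases below we
shall have $j_i\geq-2$ and $D>8$. Since $\mu_i^2\geq\max(4T^2,c^2-8D)$, we get
$\mu_i>0$, and (\ref{key}) holds.

\medskip
{\em Case (i).} If no $\eta_0,D_0$ work, there is a sequence of extremal
configurations with $\eta\to0$ and $D\to\infty$. Inequality (\ref{below}) holds
with $v_i=2\omega+\eps_0r_i$. Here $\omega=\eta(p-1.9p^2)$, so
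$$E_1\leq\eta\,(3p-7.6p^2+\eps_0)\leq0.3\,\eta,\qquad
E_2\leq\eta\,(5p-7.6p^2-1+2\eps_0)\leq-0.17\,\eta .$$
We have $\rho_ir_i\leq10\eta$ and $\omega\leq r_1$. Hence $\rho_iE_i$ and
$\rho_ig_i$ are $O(\eta)$, and $j_i\to1$. Put $\tau=\eta T^2/7$. From (\ref{Q}) and
$(\rho_i-1)^2\leq\rho_ic$ we obtain, for a suitable $\tilde c=(1+o(1))c+9$,
\begin{equation}\label{small}
0\leq Q_1\leq2D(\tilde c+3\tau),\qquad
0\leq Q_2\leq2D(\tilde c-\tau)-\delta_2^2\mu_2 .
\end{equation}
In particular $\tau\leq\tilde c$. If $c$ were bounded along a subsequence, then
$\eta D$ and $K_2$ would be bounded, so $\delta_2^2\mu_2\sim8D^{3/2}$, contrary to
(\ref{small}). Thus $c\to\infty$ and $\eta T^2=O(c)$. Since
$(\tilde c+3\tau)(\tilde c-\tau)\leq\frac43\tilde c^2$,
$$Q_1Q_2\leq\big(\tfrac{16}3+o(1)\big)c^2D^2 .$$

On the other hand $c\leq h_i=O(c)$, $\sigma_i\geq2c$ and
$0<\delta_i\leq2Dj_i/c$. Therefore
$$\delta_ih_k=O(\delta_ic)=O\Big(\frac{\delta_ic^2+\delta_icT^2}{D}\Big)
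=O\Big(c+\frac{\delta_icT^2}{2D}\Big).$$
As $\sigma_k\to\infty$, this term is negligible in (\ref{L}), and
\begin{align*}
L_i&\geq(1-o(1))\,\sigma_k\Big(c+\frac{\delta_icT^2}{2D}\Big)\\
&=(1-o(1))\,\frac{\sigma_k}{\sigma_i}\,c\,(\sigma_i+2j_iT^2)
\geq(2-o(1))\,\frac{\sigma_k}{\sigma_i}\,cD .
\end{align*}
So $4L_1L_2\geq(16-o(1))c^2D^2$, which contradicts (\ref{key}). This fixes
$\eta_0$.

\medskip
{\em Case (ii).} Suppose that there is a sequence of extremal configurations with
$D\to\infty$. The implied constants may now depend on $\eta_0$. Put $Z=a\eta$ and
$Y=\rho r_1/(1+r_1)$. Then
\begin{equation}\label{YZ}
\frac1{r_1}=\frac2\eta+\frac{\rho-1}Z,\qquad \omega=\frac YZ\,r_1(1+r_1),\qquad
\frac{(\rho-1)(Z-Y)}Z=Y-1+\frac{2Y}\eta .
\end{equation}
It follows that $Y<Z$, $-2\leq j_1\leq1$, $1\leq j_2\leq1+r_2$ and
$r_2\geq\eta_0/4$. If $\rho\to\infty$, then $r_1\to0$, $\omega\to0$ and $Z-Y\to0$.

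Assume first that $\rho\to\infty$ and $c/D\to0$ along a subsequence. Inequality
(\ref{below}) holds with $v_i=2\omega+2\eps_0r_i^2$, and then eventually
$E_2\leq-\frac12r_2(1+r_2)$. Since $A_2=o\big(D(1+r_2)^2\big)$, $T^2\sim D$ and
$\rho_2\leq1$, formula (\ref{Q}) gives $Q_2<0$, a contradiction.

So, after passing to a subsequence, either $\rho$ is bounded, or $\rho\to\infty$
and $c/D$ is bounded away from zero. We now take
$$v_1=\tfrac12r_1(1+r_1)\big(1+2.9\min(Y,1/Y)\big),\qquad v_2=\tfrac12r_2(1+r_2).$$
Let us check (\ref{below}). As $r_1\leq r_2$,
$$\omega\Big(\frac1{v_1}+\frac1{v_2}\Big)\leq\frac{2J}Z,\qquad
J=\frac Y{1+2.9\min(Y,1/Y)}+Y\,\frac{r_1}{r_2}.$$
If $Y\leq1$, then $J\leq1+1/3.9<Z/2-0.04$. If $Y\geq1$, then (\ref{YZ}) gives
$$\frac{r_2}{r_1}=1+\frac{\eta(\rho-1)}Z\geq\frac{Z+Y}{Z-Y},$$
whence
$$J\leq\frac{Y^2}{Y+2.9}+\frac{Y(Z-Y)}{Z+Y}
=\frac{YZ}{Y+Z}-\frac{Y^2(2.9-Z)}{(Y+Z)(Y+2.9)}\leq\frac Z2-0.006 .$$
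In both cases $2J/Z\leq1-4\eps_0$. By the Cauchy--Schwarz inequality, the first
term of $\mathcal H$ is at least $-(1-4\eps_0)(v_1db_1^2+v_2db_2^2)$. Since
$v_i\geq r_i^2/2$, the second is at least $-4\eps_0(v_1db_1^2+v_2db_2^2)$. This
proves (\ref{below}).

With this choice $E_2=0$ and $E_1=2.9\,r_1(1+r_1)\min(Y,1/Y)$. Thus
$E_1\leq2.9\,\rho r_1^2$ and $\rho E_1\leq2.9\,(1+r_1)^2$, so that
\begin{equation}\label{E1}
E_1(T^2+\rho c)\leq2.9\,A_1 .
\end{equation}
In each of the two remaining alternatives, $K_i$ is comparable to $D(1+r_i)$ and
$A_i$ is comparable to $D(1+r_i)^2$. (If $\rho$ is bounded, use that $r_1$ is then
bounded away from zero.) Hence the numbers
$$M_i=2DA_i/K_i^2$$
stay in a compact subset of $(0,\infty)$. Moreover $j_i=O(1+r_i)$,
$\mu_i/K_i\to1$, $\delta_i=O(1)$ and $h_i=O(K_i)$.

Consider the term $2g_i(\rho_i-1)^2$ in (\ref{Q}). It is $O((1+r_i)^2)$ when
$\rho_i$ is bounded. When $\rho_1\to\infty$ it is eventually negative, because
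$1<Y<2.8$ implies $g_1<0$. Together with (\ref{E1}), this gives
$$Q_1/K_1^2\leq3.9\,M_1+o(1),\qquad Q_2/K_2^2\leq M_2+o(1).$$
In (\ref{L}), the last two terms are $o(K_1K_2)$, and
$\delta_i/(2D)=2j_i/\sigma_i$. By (\ref{ident}),
$$\frac{L_i}{K_1K_2}=\frac{2\,(h_iK_i+j_icT^2)}{K_i^2}+o(1)=M_i+o(1).$$
Now (\ref{key}) yields $3.9\,M_1M_2\geq4M_1M_2-o(1)$, a contradiction. \qed

\section{Horoball Theorem}

In this section $\Sigma$ and $U$ are as in Theorem \ref{horo}, and $B=\{b>0\}$. We
assume that $U\cap B$ has two distinct components $U_1,U_2$. They are closed in $B$
and open in $U$. We show first that both reach arbitrarily large depth, and then
that they move apart as they do so.

The first lemma is a form of the halfspace theorem for horocylinders
\cite{HRS,Ma1}, which goes back to the argument of D. Hoffman and W. Meeks
\cite{HM}. We give a direct proof, with a barrier modelled on the superharmonic
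functions of \cite{CKMR}.

\begin{lemma}\label{deep}
The depth $b$ is unbounded on $U_1$ and on $U_2$.
\end{lemma}

{\bf Proof.} Suppose that $b_0=\sup_{U_1}b$ is finite. If it is attained, the
Maximum Principle and analytic continuation give $\Sigma=\{b=b_0\}$ and
$U=\{b\leq b_0\}$, so $U\cap B$ is connected. Hence it is not attained. Put
$$\xi=x/y,\qquad \lambda=\sqrt{\xi^2+t^2},\qquad f=\log\lambda .$$
There is $\delta\in(0,b_0)$ such that $\lambda>1$ on $U_1\cap\{b\geq b_0-\delta\}$.

We work in the orthonormal frame $(y\partial_x,\beta,\partial_t)$, with indices
$1,\beta,t$. From $\nabla\xi=y\partial_x-\xi\beta$ and
$\Hess\xi(e,e)=\xi|e^h|^2$ one computes
$$f_1^2+f_t^2=\lambda^{-2},\qquad f_{11}+f_{tt}=-f_\beta=\xi^2/\lambda^2,$$
$$f_{1\beta}=-\xi/\lambda^2+2\xi^3/\lambda^4,\qquad f_{t\beta}=2t\xi^2/\lambda^4 .$$
So, for $\lambda\geq1$, there is an absolute constant $C$ that bounds $|\Hess f|$
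and $\lambda\,(f_{1\beta}^2+f_{t\beta}^2)^{1/2}$.

Let $\kappa=2C+1$ and $F=e^{\kappa(b-b_0)}-\eps f$. For small $\eps>0$, the function
$F$ attains its maximum on $U_1\cap\{b\geq b_0-\delta\}$ at a point with
$b>b_0-\delta$. There
$$N=\frac{\nabla F}{|\nabla F|}=\cos\theta\,\beta+\sin\theta\,e,\qquad
\tan\theta=\frac{\eps}{\lambda F_\beta}>0,$$
with $e$ a unit vector orthogonal to $\beta$. By (\ref{hessb}),
$F_{11}+F_{tt}=-F_\beta\geq-|\nabla F|$. As in Lemma \ref{max},
\begin{align*}
0&\geq{\rm tr}_{N^\perp}\Hess F+|\nabla F|\geq F_{\beta\beta}-\Hess F(N,N)\\
&=\sin^2\theta\,(F_{\beta\beta}-F_{ee})-2\sin\theta\cos\theta\,F_{e\beta}\\
&\geq\sin^2\theta\,\big(\kappa^2e^{\kappa(b-b_0)}-2C\eps-2CF_\beta\big).
\end{align*}
Since $F_\beta\leq\kappa e^{\kappa(b-b_0)}+\eps$, the last expression is positive
for small $\eps$. This is a contradiction. \qed

To obtain maxima on noncompact sets we subtract a small multiple of
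$$\chi(P,t)=\log\cosh{\rm dist}(P,P_0)+\log\cosh(t-t_0).$$
This function is nonnegative and proper, and its gradient and Hessian are bounded
independently of the center $(P_0,t_0)$.

\begin{lemma}\label{apart}
For every $D_0$ there is $b_*>0$ such that $D\geq D_0$ for all pairs in
$U_1\times U_2$ with $b_1,b_2\geq b_*$.
\end{lemma}

{\bf Proof.} Otherwise there are arbitrarily deep pairs with $D<D_0$. Given
$\eps>0$, center $\chi$ at the first point of such a pair, and put
$F=-D^{1/4}-\eps\chi(X_1)$. If the pair is deep enough, the set
$\{F\geq-D_0^{1/4}\}$ is a compact subset of $B\times B$. So $F$ has a maximum on
$U_1\times U_2$. At this maximum $0<D\leq D_0$ and $F$ is extremal. Move $X_1$ to a
fixed point by an isometry, and let $\eps\to0$ along a sequence for which $X_2$
converges.

Suppose that $D$ has a positive limit. Then $-\log D$ is extremal at the limit
pair. Apply Lemma \ref{formula} with $r_i=v_i=0$. We have $\mu^2=c^2+4D$ and
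$\delta=\mu-c>0$, and (\ref{Q2}) and (\ref{L}) give
$$Q_i=(4-\delta)\mu^2+4cT^2,\qquad L_i=2\mu^2+2cT^2 .$$
Thus $Q_i<2L_i$, contrary to (\ref{key}).

Suppose that $D\to0$, and measure vectors with a fixed Euclidean norm on
$\mathbb L^4$. We have
$$4D^{3/4}\nabla_1F=-2w-cP_1+O(\eps D^{3/4}),\qquad 4D^{3/4}\nabla_2F=2w-cP_2 .$$
Both vectors have length $(2+o(1))\sqrt D$, and $N_1+N_2=o(D^{1/4})$. Since also
$P_1-P_2=O(\sqrt D)$, we can choose the bases in (\ref{test}) so that
$e_k-f_k=o(D^{1/4})$. Take $s_1=s_2=1$. Then
$$4D^{3/4}\Hess F(V_k,V_k)\geq-\Hess D(V_k,V_k)-O(\eps D^{3/4})\geq-o(\sqrt D).$$
So $4D^{3/4}$ times the left side of (\ref{test}) is at least $(4-o(1))\sqrt D$,
which is positive. This is again a contradiction. \qed

{\bf Proof of Theorem \ref{horo}.} Let $\eta_0,D_0$ be given by Proposition
\ref{noext}, and $b_*$ by Lemma \ref{apart}. Write $\underline b=\min(b_1,b_2)$, and
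let $\mathcal P$ be the closed set of pairs in $U_1\times U_2$ with
$\underline b\geq b_*$. On $\mathcal P$ we have $D\geq D_0>1$.

Let $\eta,a>0$, and suppose that some pair in $\mathcal P$ satisfies
\begin{equation}\label{start}
\eta\,(\underline b-b_*-C_a)>\log D .
\end{equation}
Let $m_0$ be the value of $m_a$ at this pair. Let $\Phi$ be a smooth nondecreasing
function, with $\Phi(m)=\eta m$ for $m\leq m_0$. Assume that $a$ and $\Phi$ satisfy
(i) everywhere, or satisfy (ii) everywhere. We claim that $F=\Phi(m_a)-\log D$
cannot have both of the following properties.
\begin{itemize}
\item $F$ is bounded above on $\mathcal P$.
\item $D$ is bounded on each set $\mathcal P\cap\{F\geq{\rm const}\}$.
\end{itemize}
Indeed, suppose that it has both. Then $F-\eps\chi(X_1)$ attains a maximum on
$\mathcal P$. Where $\underline b=b_*$ we have $F\leq\eta(b_*+C_a)$, and by
(\ref{start}) this is smaller than the value of $F$ at the given pair. So, for
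small $\eps$, the maximum has $\underline b>b_*$, and $F-\eps\chi(X_1)$ is extremal
there by Lemma \ref{max}. At these maxima $F$ is bounded below, hence $D$ is
bounded. The isometries $(x,y,t)\mapsto(\alpha x+x_0,\alpha y,t+t_0)$ act
transitively and change $b$ and $m_a$ by constants. Use them to move $X_1$ to a
fixed point, and let $\eps\to0$. Along a subsequence, $X_2$ and the values of
$\Phi',\Phi''$ converge. The limit is an extremal $2$-jet of the kind excluded by
Proposition \ref{noext}. This proves the claim.

Call $\eta>0$ {\em attained} if $\eta\,\underline b-\log D$ is unbounded above on
$\mathcal P$. In that case (\ref{start}) holds for some pair, whatever the value of
$a$. We conclude in three steps.

\medskip
{\em Step 1. If $\eta\geq\eta_0$ and (\ref{start}) holds for some pair with
$a=2.8/\eta$, then $0.95\,\eta$ is attained.} Choose $\Phi$ so that $\Phi'$
decreases from $\eta$ to $\frac{13}{14}\eta$ and is then constant. If the decrease
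is slow enough, (ii) holds everywhere. If $0.95\,\eta$ were not attained, we would
have
$$F\leq{\rm const}-\big(0.95-\tfrac{13}{14}\big)\eta\,\underline b
\quad\mbox{on }\mathcal P .$$
Then $F$ is bounded above. On each superlevel set of $F$ the depth $\underline b$
is bounded, and therefore so is $D$. This contradicts the claim.

\medskip
{\em Step 2. Some $\eta<\eta_0$ is attained.} By Lemma \ref{deep} there is a pair
with $\underline b>b_*$. Since $C_a\to0$ as $a\to0$, this pair satisfies
(\ref{start}) with $a=2.8/\eta$ for all large $\eta$. Start from such an
$\eta\geq\eta_0$, and apply Step 1 finitely many times.

\medskip
{\em Step 3. No $\eta<\eta_0$ is attained.} Otherwise (\ref{start}) holds for some
pair with $a=10$. Choose $\Phi$ so that $\Phi'$ decreases from $\eta$ to $0$, with
$|\Phi''|\leq\eps_0\Phi'$, and is eventually a multiple of $e^{-\eps_0m/2}$. Then
(i) holds everywhere and $\Phi$ is bounded above. So $F$ has both properties in
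the claim, which is impossible.

\medskip
Steps 2 and 3 contradict each other. Hence $U\cap B$ has at most one component.
\qed

\section{Classification Theorem}

We recall a theorem of L. Hauswirth, H. Rosenberg and J. Spruck \cite{HRS}:
{\em a complete $H=\frac12$ surface in $\hr$ that is transverse to $\partial_t$ is
an entire vertical graph.}

We also need the fact that $1/y$ is subharmonic on every $H=\frac12$ surface. Let
$N$ be the unit normal in the direction of the mean curvature vector, and
$\nu=\la N,\partial_t\ra$. By (\ref{hessb}),
\begin{equation}\label{sub}
\Delta_\Sigma(1/y)=\big(1+\nu^2-\la N,\beta\ra\big)/y\geq0 .
\end{equation}

\medskip
{\bf Proof of Theorem \ref{main}.} If $\nu$ has no zero, then $\Sigma$ is an entire
graph by \cite{HRS}. Suppose that $\nu(q)=0$. There is a horocylinder tangent to
$\Sigma$ at $q$, with the same mean curvature vector. We may assume that it is
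$\{b=0\}$, and we put $B=\{b>0\}$. Suppose, by contradiction, that $\Sigma$ is not
this horocylinder. By analyticity the two surfaces do not coincide near $q$.

Near $q$, the surface $\Sigma$ is a graph $b=u(x,t)$ and $U=\{b\leq u\}$. By the
Maximum Principle there are $k\geq2$ sectors of $\Sigma$ at $q$ on which $b>0$.
They alternate with $k$ sectors on which $b<0$. Let $\Sigma_1,\Sigma_2$ be two
different sectors on which $b>0$.

We claim that $\Sigma_1$ and $\Sigma_2$ lie in the same component of
$\Sigma\cap B$. Let $\Sigma_0$ be the component that contains $\Sigma_1$. By
Theorem \ref{horo}, the manifold with boundary $U\cap B$ is connected, and hence so
is its interior. Join a point of $\Sigma_1$ to a point of $\Sigma_2$ by a path
through this interior. Near $q$, the set $B\setminus U=\{b>\max(u,0)\}$ is
connected, so we can return by a path through $B\setminus U$. We obtain a loop in
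$B$ that crosses $\Sigma$ exactly twice, once in $\Sigma_1$ and once in $\Sigma_2$.
The surface $\Sigma_0$ is properly embedded in the simply connected manifold $B$,
so the loop crosses it an even number of times. Hence $\Sigma_2\subset\Sigma_0$, as
claimed.

Consequently there is a Jordan curve $\gamma\subset\Sigma$, with
$\gamma\setminus\{q\}\subset B$, that arrives at $q$ through $\Sigma_1$ and leaves
through $\Sigma_2$. Each side of $\gamma$ contains, near $q$, a sector on which
$b<0$. Since $\Sigma$ is simply connected, one of the two sides is a compact disk.
On the boundary of this disk $1/y\leq1$, while $1/y>1$ at some interior points.
This contradicts (\ref{sub}). \qed

{\bf Proof of Corollary \ref{strong}.} By Theorem \ref{main}, $\Sigma$ is an entire
graph or a horocylinder. A properly immersed $H=\frac12$ surface in the mean convex
side of an entire $H=\frac12$ graph is a vertical translate of that graph
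\cite{Ma2}. A properly embedded $H=\frac12$ surface in the mean convex side of a
horocylinder is a horocylinder \cite{HRS,Ma1}. \qed

\end{document}
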